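\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{nota*}{Notation}
\newtheorem*{conv}{Conventions}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_{m}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\wt}{\widetilde}
\newcommand{\kb}{\overline{\kappa}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dv}{div}

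\title[Rationality of affine homology 3-cells]{On the rationality of affine homology 3-cells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Van de Ven's rationality problem in dimension three. We prove that every affine homology $3$-cell of logarithmic Kodaira dimension $0$, $1$ or $2$ is rational. We also prove that every affine homology $3$-cell which is not of log general type is rationally connected and carries only trivial algebraic vector bundles.
\end{abstract}

\tableofcontents

\section{Introduction}

The ground field is $\C$ unless another one is named.

An \emph{affine homology $n$-cell} is a smooth affine variety of dimension $n$ with the integral homology of a point. The study of compactifications of homology cells was begun by A.~Van de Ven \cite{Ven}, in connection with Hirzebruch's problem on compactifications of $\C^{n}$. In dimension three, the homology cells lying in a prescribed kind of projective variety have been analyzed in several cases. M.~Furushima \cite{Fur} treated Fano $3$-folds with $b_{2}=1$, T.~Kishimoto \cite{Kis} certain Fano pairs with $b_{2}=2$, and M.~Nagaoka \cite{Nag} quadric fibrations with a fiber in the boundary. All the compactifications found there are rational.

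Here we prescribe no compactification, and consider the following form of Van de Ven's problem (see \cite[Question 8]{AO}).

\begin{prob}\label{prob}
Is every affine homology $n$-cell $U$ rational?
\end{prob}

For $n=2$ the answer is affirmative. The case of logarithmic Kodaira dimension $\kb(U)\le 1$ belongs to T.~Fujita's theory \cite{Fuj}, and R.~V.~Gurjar and A.~R.~Shastri \cite{GS} settled the case of log general type.

For $n=3$, the earlier results that we know of concern explicit families or assume a group action. S.~Kaliman and N.~Saveliev \cite{KS} proved that a contractible smooth affine $3$-fold with a non-trivial action of the additive group is rational. Homology $3$-cells with $\Gm$-actions and $\C^{*}$-fibrations were studied in \cite{GKMMR}. Recently H.~Liu and B.~Roy \cite{LR} proved that all Koras--Russell $3$-folds are rational. They also showed that vector bundles on a rationally connected contractible affine $3$-fold are trivial, and asked whether rational connectedness always holds.

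Our main result assumes only a bound on the Kodaira dimension.

\begin{thm}\label{thm:main}
Every affine homology $3$-cell $U$ with $0\le\kb(U)\le 2$ is rational.
\end{thm}

The second result answers the question of Liu and Roy, and the generalized Serre question on vector bundles \cite[Question 6]{AO}, for all $3$-folds which are not of log general type.

\begin{thm}\label{thm:rc}
Let $U$ be an affine homology $3$-cell with $\kb(U)\le 2$. Then:
\begin{enumerate}
\item[\textup{(1)}] Every smooth projective compactification of $U$ is rationally connected.
\item[\textup{(2)}] Every algebraic vector bundle on $U$ is trivial.
\end{enumerate}
\end{thm}

Both theorems depend on a rationality criterion, which uses the following notion.

\begin{defi}
A $3$-fold is \emph{$\C^{*}$-fibered} if some dense open subset has a dominant morphism to a surface whose general fibers are isomorphic to $\C^{*}$.
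\end{defi}

\begin{thm}\label{thm:fib}
Every $\C^{*}$-fibered affine homology $3$-cell is rational.
\end{thm}

The two punctures of a fiber may be interchanged by monodromy. In that case the fibration does not come from a group action, and we have to prove the rationality of a conic bundle which may have no section. One consequence is a conic bundle counterpart of the compatible compactifications of \cite{Nag}.

\begin{cor}\label{cor:conic}
Let $X\to S$ be a conic bundle structure on a smooth projective $3$-fold and $U\subset X$ an affine homology $3$-cell. If exactly one component of $X\setminus U$ dominates $S$, then $X$ is rational.
\end{cor}

We do not solve Problem \ref{prob} for $n=3$ completely. When $\kb(U)=-\infty$ we obtain only rational connectedness, and the case $\kb(U)=3$ is not treated.

\medskip

The paper is organized in the following way.

In \S\ref{sec:pre}, we list the known results on surfaces and fibrations that we use.

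In \S\ref{sec:top}, we draw the first consequences of acyclicity.

In \S\ref{sec:fib}, we prove Theorem \ref{thm:fib}. The vanishing of $H^{3}(U)$ bounds the Euler number of an open part of the base. In the twisted case the Bogomolov--Miyaoka--Yau inequality then gives a pencil of rational curves meeting the discriminant at most twice.

In \S\ref{sec:cy}, we treat homology cells fibered over $\A^{1}$ by log Calabi--Yau surfaces. We integrate the periods of the volume form, and deduce that the family becomes constant on a cyclic cover with two branch points.

In \S\ref{sec:proof}, we show that these two situations cover Theorem \ref{thm:main}, and we prove Theorem \ref{thm:rc}.

\begin{nota*}
The following symbols are fixed.
\begin{itemize}
\item $U$: an affine homology $3$-cell, with coordinate ring $R$.
\item $S_{\reg}$: the smooth locus of $S$.
\item $b_{i}(S)$, $\chi(S)$: the Betti numbers and the topological Euler number.
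\item $q(S)$, $p_{g}(S)$: the irregularity and the geometric genus of a smooth projective model of a surface $S$.
\item $W_{\bullet}$: the weight filtration of a mixed Hodge structure.
\end{itemize}
\end{nota*}

\begin{conv}
Homology and cohomology have rational coefficients unless others are shown.

For a rational $m$-canonical form $\eta$ and a normalized divisorial valuation $w$, put $a(w,\eta)=1+\mathrm{ord}_{w}(\eta)/m$. In a finite extension this number is multiplied by the ramification index. We call $\eta$ \emph{logarithmic} if $a(w,\eta)\ge0$ for all $w$. The logarithmic plurigenera of a smooth variety count its regular logarithmic forms.

Let $k\subset\C(U)$ be a subfield. A prime divisor of $U$ is \emph{horizontal} if its valuation is trivial on $k$, and \emph{vertical} otherwise.
\end{conv}

\section{Open surfaces and fibrations}\label{sec:pre}

\begin{thm}\label{thm:known}
The following statements hold.
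\begin{enumerate}
\item[\textup{(a)}] \textup{(\cite{GPS}, \cite[Theorem 1.1]{Pal})} A normal surface with the rational homology of a point is birationally ruled.
\item[\textup{(b)}] \textup{(\cite{Lan})} Let $S$ be a normal affine surface with only quotient singularities, with local fundamental groups $G_{x}$. If $\kb(S_{\reg})=2$, then $\chi(S_{\reg})+\sum_{x}1/|G_{x}|>0$. In particular $\chi(S)>0$.
\item[\textup{(c)}] Let $V\to B$ be a dominant morphism of smooth varieties with irreducible general fiber $F$. If $\kb(V)\ge0$, then $\kb(F)\ge0$. Moreover $\kb(V)\ge\kb(F)+\kb(B)$ if $\dim F=1$ \textup{\cite{Kaw}} or if $V$ is affine \textup{\cite{Fjn}}.
\item[\textup{(d)}] \textup{(\cite[Chapter 3, \S1.7]{Miy})} Consider a fiber of a $\C^{*}$-fibration on a smooth affine surface. All connected components of its support are affine lines, with at most one exception. The exception is $\C^{*}$ or two affine lines meeting in one point.
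\item[\textup{(e)}] \textup{(\cite{Isk})} Let $Y$ be a del Pezzo surface, or a conic bundle over $\P^{1}$, defined over the $C_{1}$-field $\C(t)$. If $K_{Y}^{2}\ge5$, then $Y$ is rational over $\C(t)$.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:surf}
Let $S$ be a normal affine surface with only quotient singularities.
\begin{enumerate}
\item[\textup{(1)}] The image of $H^{2}_{c}(S)\to H^{2}(S)$ is $W_{2}H^{2}(S)$.
\item[\textup{(2)}] If $q(S)=0$ and $\chi(S)\le0$, then a dense open subset of $S_{\reg}$ is fibered over a rational curve with general fiber $\A^{1}$ or $\C^{*}$. In particular $S$ is rational.
\end{enumerate}
\end{lem}

\begin{proof}
(1): Take a completion $\overline S$ which is smooth along the boundary, and let $N\subset H^{2}(\overline S)$ be the span of the boundary curves. Then $W_{2}H^{2}(S)=H^{2}(\overline S)/N$, and the image of $H^{2}_{c}(S)$ is that of $N^{\perp}$. As $S$ is affine, $N$ contains a class of positive square. The Hodge index theorem gives $H^{2}(\overline S)=N\oplus N^{\perp}$.

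(2): We have $b_{1}(S)>0$ and $q(S)=0$, so $S_{\reg}$ has a non-constant unit. It induces a morphism $S_{\reg}\to B$ to a curve with $\kb(B)\ge0$, whose general fiber $C$ is an irreducible affine curve. If $\kb(C)\le0$, this is the required fibration. Otherwise $\kb(S_{\reg})=1$ by Theorem \ref{thm:known} (b) and (c). The general fiber of the logarithmic Iitaka fibration is then $\C^{*}$, because $S$ contains no complete curve.
\end{proof}

\section{Consequences of acyclicity}\label{sec:top}

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item[\textup{(1)}] The ring $R$ is factorial and $R^{\times}=\C^{\times}$.
\item[\textup{(2)}] There is no non-zero logarithmic $p$-form on $U$ for $p>0$. Hence a curve rationally dominated by $U$ is rational, and a surface rationally dominated by $U$ has $q=p_{g}=0$.
\item[\textup{(3)}] If $X$ is a compactification of $U$ with simple normal crossing boundary, then every boundary component $E$ has $p_{g}(E)=0$.
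\end{enumerate}
\end{lem}

\begin{proof}
For (1) see \cite[Corollary 1.20]{Fuj}. Logarithmic $p$-forms inject into $H^{p}(U,\C)$ by \cite{Del}, which gives (2). In the exact sequence
\[
H^{0}(K_{X}+E)\to H^{0}(K_{E})\to H^{1}(K_{X})
\]
the outer terms vanish by (2) and Hodge symmetry, which gives (3).
\end{proof}

By (1) there is a nowhere vanishing regular $3$-form on $U$. We denote it by $\Omega$.

\begin{lem}\label{lem:quot}
Let $k\subset\C(U)$ be a subfield of transcendence degree $1$ or $2$ over $\C$. Let $R_{k}$ be the intersection of the local rings of the horizontal prime divisors, and suppose that $R_{k}^{\times}=k^{\times}$. Then:
\begin{enumerate}
\item[\textup{(1)}] $A=R\cap k$ is a finitely generated factorial ring with fraction field $k$.
\item[\textup{(2)}] The generic fiber of $f\colon U\to S=\Spec A$ is $\Spec R_{k}$.
\item[\textup{(3)}] For each prime divisor $\Gamma\subset S$, the divisor $f^{*}\Gamma$ is prime and dominates $\Gamma$. Every vertical prime divisor has this form.
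\end{enumerate}
\end{lem}

\begin{proof}
An equation $p\in R$ of a vertical prime divisor is a unit of $R_{k}$. So $p\in A$, and $pR\cap A=pA$. Every element of $k^{\times}$ has vertical divisor, so up to a constant it is a product of powers of such equations. This proves everything except finite generation, which is Zariski's theorem on Hilbert's fourteenth problem in transcendence degree at most two.
\end{proof}

\begin{lem}\label{lem:zero}
Let $f\colon U\to S$ be a dominant morphism to an affine surface. Let $S^{\circ}\subset S$ be an open subset on which $R^{2}f_{*}\Q$ vanishes, and put $\varepsilon=R^{1}f_{*}\Q|_{S^{\circ}}$. Then the map $H^{2}_{c}(S^{\circ},\varepsilon)\to H^{2}(S^{\circ},\varepsilon)$ is zero.
\end{lem}

\begin{proof}
The map factors through the term $E_{2}^{2,1}=H^{2}(S,R^{1}f_{*}\Q)$ of the Leray spectral sequence. We have $E_{2}^{4,0}=0$ by Artin vanishing, and $H^{3}(U)=0$. Therefore $E_{2}^{2,1}=d_{2}E_{2}^{0,2}$. The term $E_{2}^{0,2}$ restricts to zero over $S^{\circ}$, and hence so does $E_{2}^{2,1}$.
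\end{proof}

\section{Proof of Theorem \ref{thm:fib}}\label{sec:fib}

Suppose that $U$ is $\C^{*}$-fibered, and let $k$ be the function field of the base. The generic fiber is $C\setminus P$, where $C$ is a smooth conic over $k$ and $P$ is a reduced divisor of degree two. The horizontal prime divisors of $U$ correspond to the closed points of $C\setminus P$ and possibly to points of $P$. They cannot exhaust $P$, because $R\not\subset k$. This leaves three cases:
\begin{itemize}
\item $P$ consists of two rational points and $R_{k}=k[\xi]$.
\item $P$ consists of two rational points and $R_{k}=k[\xi,\xi^{-1}]$.
\item $P$ is one closed point of degree two and $\Spec R_{k}=C\setminus P$.
\end{itemize}
In the first two cases $\C(U)=k(\xi)$, so it is enough to prove that $k$ is rational.

\subsection{The case of affine lines}

Assume that $R_{k}=k[\xi]$, and take $f\colon U\to S$ as in Lemma \ref{lem:quot}. Its non-empty fibers are affine of pure dimension one, and its general fiber is $\A^{1}$. Hence $R^{0}f_{!}\Q=0$, and the support of $R^{1}f_{!}\Q$ has dimension at most one. Since $H^{4}_{c}(U)=H^{5}_{c}(U)=0$, the Leray spectral sequence gives $H^{i}_{c}(S,R^{2}f_{!}\Q)=0$ for $i=2,3$.

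Outside a finite subset of $S$, the morphism $f$ is faithfully flat. There the trace map $R^{2}f_{!}\Q\to\Q$ is surjective, and its kernel is supported on curves. Finite sets do not affect $H^{i}_{c}$ for $i\ge2$. So $H^{2}_{c}(S_{\reg})=H^{3}_{c}(S_{\reg})=0$, and by duality $H^{1}(S_{\reg})=H^{2}(S_{\reg})=0$.

As $H^{3}(S)=0$, the Mayer--Vietoris sequence shows that the link of each singular point has $b_{2}=0$, and therefore $b_{1}=0$. The same sequence now gives $b_{1}(S)=b_{2}(S)=0$. By Theorem \ref{thm:known} (a) and $q(S)=0$, the surface $S$ is rational.

\subsection{The untwisted case}

Assume that $R_{k}=k[\xi,\xi^{-1}]$. Call a vertical prime divisor \emph{monomial} if its valuation $w$ satisfies
\[
w\Bigl(\sum a_{i}\xi^{i}\Bigr)=\min_{i}w(a_{i}\xi^{i})\qquad(a_{i}\in k).
\]
Since $U$ contains the product of $\C^{*}$ and a surface with function field $k$, only finitely many vertical prime divisors are not monomial. Let $h_{1},\dots,h_{r}$ be their equations and $h=\prod h_{i}$. Each $h_{i}$ is a unit of $k[\xi,\xi^{-1}]$, so it is homogeneous in $\xi$.

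The ring $R[1/h]$ is cut out of $k[\xi,\xi^{-1}]$ by monomial valuations. It is therefore graded, and $\Gm$ acts on $U_{1}=\Spec R[1/h]$.

Suppose first that the grading has only one sign. By the theorem of Bia{\l}ynicki-Birula, $U_{1}$ is a Zariski locally trivial affine space bundle over its fixed locus $Z\cong U_{1}/\!/\Gm$. If $Z$ were a surface, it would be an invariant horizontal divisor, and there is none. So $Z$ is a point or a rational curve, and $U$ is rational.

From now on both signs occur. Then $S_{1}=U_{1}/\!/\Gm$ is a normal affine surface with function field $k$. It has only quotient singularities by the slice theorem.

\begin{lem}\label{lem:pure}
The Hodge structure $H^{2}(S_{1})$ is pure of weight $2$.
\end{lem}

\begin{proof}
Choose a small smooth open subset $T\subset S_{1}$ whose preimage is $V=T\times\C^{*}$. For $\gamma\in H^{2}(S_{1})$, consider $\gamma\cup(\xi)\in H^{3}(V)$, where $(\xi)$ is the class of $d\xi/2\pi i\xi$. We claim that its residue vanishes at the generic point of every prime divisor $E\subset U\setminus V$.

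We use the residues on the cohomology of function fields, defined as the limit of the Betti cohomology of Zariski open subsets (see \cite{CTV}). This cohomology vanishes above the transcendence degree. Let $w$ be the valuation of $E$, which is vertical.

If $E$ meets $U_{1}$, the residue is $w(\xi)\gamma|_{E}$. It vanishes generically, because the image of $E$ in $S_{1}$ has dimension at most one.

Suppose that $E$ is not monomial. The residue field $k_{0}$ of $w|_{k}$ has transcendence degree at most one. Take the least $e>0$ such that $w(\xi^{e})=w(a)$ for some $a\in k^{\times}$, and put $\zeta=\xi^{e}/a$. The residue class $\bar\zeta$ is algebraic over $k_{0}$, since otherwise $w$ would be monomial. As $\gamma\cup(a)\in H^{3}(k)=0$, we have $e\,\gamma\cup(\xi)=\gamma\cup(\zeta)$. The residue of this class is a multiple of $\partial_{w|_{k}}(\gamma)\cup(\bar\zeta)$, which lies in $H^{2}(k_{0}(\bar\zeta))=0$. The claim is proved.

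By the Gysin sequence, all the classes $\gamma\cup(\xi)$ extend to $U\setminus Z$ for some closed subset $Z$ of dimension at most one. Since $H^{3}(U)=0$, the group $H^{3}(U\setminus Z)$ injects into $H^{4}_{Z}(U)$, which is pure of weight $4$. By the K\"unneth formula, the image of $H^{2}(S_{1})\to H^{2}(T)$ is pure of weight $2$. So is the kernel, which is spanned by classes of curves.
\end{proof}

\begin{lem}\label{lem:b2}
It holds that $b_{2}(S_{1})=0$.
\end{lem}

\begin{proof}
Suppose not. By Lemma \ref{lem:pure} and $p_{g}(S_{1})=0$, some Cartier divisor $\Gamma$ on $S_{1}$ has a non-zero class in $H^{2}(S_{1})$. As $\Pic U_{1}=0$, its pullback is the divisor of a rational function $u$. This function is a unit of $k[\xi,\xi^{-1}]$, so it is homogeneous of some degree $d$. Since $\Gamma$ is not principal, $d\ne0$. Dividing $u$ by local equations of $\Gamma$, we get units of non-zero degree locally over $S_{1}$. Thus the action has no fixed point.

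If some $h_{i}$ had degree $d'\ne0$, then $d'\Gamma$ would be the divisor of $u^{d'}/h_{i}^{d}\in k$. So $h$ belongs to $A=R\cap k$, which is finitely generated by Zariski's theorem. For $f\colon U\to\Spec A$ we have $S_{1}=\{h\ne0\}$ and $f^{-1}(S_{1})=U_{1}$. As there is no fixed point, $R^{1}f_{*}\Q=\Q$ and $R^{2}f_{*}\Q=0$ on $S_{1}$.

Now $H^{2}_{c}(S_{1})\to H^{2}(S_{1})$ is zero by Lemma \ref{lem:zero}, and surjective by Lemmas \ref{lem:pure} and \ref{lem:surf} (1). This is a contradiction.
\end{proof}

If $b_{1}(S_{1})=0$, then $S_{1}$ is rational by Theorem \ref{thm:known} (a) and $q(S_{1})=0$. Otherwise $\chi(S_{1})\le0$, and $S_{1}$ is rational by Lemma \ref{lem:surf} (2).

\subsection{The twisted case}

Assume that $P$ is a closed point with residue field $k'\ne k$. Then $R_{k}^{\times}=k^{\times}$, and we take $f\colon U\to S$ as in Lemma \ref{lem:quot}. No fiber of $f$ has dimension two.

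Let $\Gamma\subset S$ be an irreducible curve. Since $f^{*}\Gamma$ is prime, the fiber over a general point of $\Gamma$ is reduced, and monodromy permutes its components transitively. Apply Theorem \ref{thm:known} (d) over a general hyperplane section of $S$. We find that this fiber is either $\C^{*}$, or a union of affine lines with $H^{0}_{c}=H^{1}_{c}=0$.

Let $\Delta$ be the union of the finitely many curves of the second kind. Put $S^{\circ}=S\setminus\Delta$ and $U^{\circ}=f^{-1}(S^{\circ})$. The surface $S^{\circ}$ is affine because $S$ is factorial. Let $\wt S$ and $\wt U$ be the normalizations of $S^{\circ}$ and $U^{\circ}$ in $k'$ and $k'\C(U)$.

\begin{lem}\label{lem:etale}
The double covers $\wt U\to U^{\circ}$ and $\wt S\to S^{\circ}$ are \'etale, and $\wt U\to\wt S$ is the quotient by a $\Gm$-action without fixed points. In particular $S^{\circ}$ has only quotient singularities.
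\end{lem}

\begin{proof}
Let $\mc O$ be the strict henselization of $S^{\circ}$ along a curve. Then $U_{\mc O}$ is a smooth affine $\mc O$-curve with closed fiber $\Gm$. Embed it into a regular projective model and contract the other components of the closed fiber. This is possible because our component has multiplicity one, and it gives an open embedding $U_{\mc O}\subset\P^{1}_{\mc O}$. The complement is a divisor, so it is the closure of $P$. It meets the closed fiber in two points, and hence consists of two disjoint sections. Thus $U_{\mc O}\cong\mathbb{G}_{m,\mc O}$.

It follows that $k'/k$ is unramified along every curve of $S^{\circ}$, so $\wt U\to U^{\circ}$ is \'etale by purity. It also follows that all vertical prime divisors of $\wt U$ are monomial for a coordinate on $(C\setminus P)_{k'}\cong\mathbb{G}_{m,k'}$. Hence $\Gm$ acts on $\wt U$ with quotient $\wt S$.

At a fixed point, the three tangent weights would include both signs. If none of them is zero, there is a fiber of dimension two. If one is zero, there is a curve in $\wt S$ over which the fibers are singular. Both are impossible. So there is no fixed point, and every fiber is one orbit.

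The covering involution of $\wt U$ conjugates the action to its inverse. If it preserved a fiber, it would act on that orbit by $z\mapsto c/z$ and have a fixed point. Therefore it acts freely on $\wt S$.
\end{proof}

Let $\varepsilon$ be the sign local system of $\wt S\to S^{\circ}$. On $S^{\circ}$ we have $R^{1}f_{*}\Q\cong\varepsilon$ and $R^{2}f_{*}\Q=0$.

\begin{lem}\label{lem:euler}
It holds that $\chi(S^{\circ})\le0$.
\end{lem}

\begin{proof}
Put $E=f^{-1}(\Delta)$. Since $U$ is acyclic, $H^{3}_{c}(U^{\circ})\cong H^{2}_{c}(E)$. Over a dense open subset $\Delta'\subset\Delta$, the map $f$ is a topological fiber bundle whose fibers have $H^{0}_{c}=H^{1}_{c}=0$. Hence
\[
H^{2}_{c}(f^{-1}(\Delta'))=H^{0}_{c}(\Delta',R^{2}f_{!}\Q)=0.
\]
So $H^{2}_{c}(E)$ injects into $H^{2}_{c}$ of finitely many curves, and it is pure of weight $2$. By duality $H^{3}(U^{\circ})$ is pure of weight $4$.

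The Gysin sequence of $\wt U\to\wt S$ gives $H^{3}(\wt U)\cong H^{2}(\wt S)(-1)$. Taking invariants, we get $H^{3}(U^{\circ})\cong H^{2}(S^{\circ},\varepsilon)(-1)$. Thus $H^{2}(S^{\circ},\varepsilon)$ is pure of weight $2$. By Lemma \ref{lem:surf} (1) for $\wt S$, it is the image of $H^{2}_{c}(S^{\circ},\varepsilon)$. So it vanishes by Lemma \ref{lem:zero}. As $\varepsilon$ is non-trivial,
\[
\chi(S^{\circ})=\chi(S^{\circ},\varepsilon)=-\dim H^{1}(S^{\circ},\varepsilon)\le0.\qedhere
\]
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:fib}]
The Brauer class of $C$ is unramified along every curve $\Gamma\subset S^{\circ}$. Indeed it becomes trivial in $\C(U)$, the divisor $f^{*}\Gamma$ is reduced, and $\C(\Gamma)$ is algebraically closed in the function field of $f^{*}\Gamma$.

By Lemmas \ref{lem:euler} and \ref{lem:surf} (2) and Tsen's theorem, $k$ is the function field of $\P^{1}_{\C(t)}$, in such a way that at most two geometric points of this line do not come from curves of $S^{\circ}$. So $C$ has a conic bundle model over $\P^{1}_{\C(t)}$ with at most two singular geometric fibers. This surface has $K^{2}\ge6$, and it is rational over $\C(t)$ by Theorem \ref{thm:known} (e).
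\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conic}]
The boundary components generate $\Pic X$, and $-K_{X}$ has degree two on a fiber. So the horizontal boundary component has degree one or two over $S$. In both cases $U$ is $\C^{*}$-fibered.
\end{proof}

\section{Homology cells fibered by log Calabi--Yau surfaces}\label{sec:cy}

The aim of this section is the following.

\begin{prop}\label{prop:cy}
Let $t\in R$ satisfy the following conditions.
\begin{enumerate}
\item[\textup{(1)}] Every fiber $F_{c}=\{t=c\}$ is a prime divisor.
\item[\textup{(2)}] A general fiber has $\kb=0$.
\item[\textup{(3)}] The form $g(t)\Omega^{m}$ is logarithmic for some $m>0$ and some non-constant polynomial $g$.
\end{enumerate}
Then $U$ is rational.
\end{prop}

\subsection{A del Pezzo model}

Let $F$ be the generic fiber of $t$, a surface over $L=\C(t)$. The $2$-form $\omega=\Omega/dt$ has no zero on $F$, and it is logarithmic by (3).

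On a completion of $F$ with simple normal crossing boundary $D$, the divisor $\dv\omega+D$ is effective and supported on $D$. The $(K+D)$-minimal model program over $L$ contracts only components of this divisor, and by (2) it contracts all of them. The resulting pair is dlt with $K+D\sim0$, and the surface is smooth outside $D$. So it is smooth, and $D$ is a connected nodal anticanonical curve.

Next run the $K$-minimal model program over $L$. Each contracted curve is a component of the boundary, or meets it transversally in one point. We obtain a smooth pair $(Y,D)$ with $D$ nodal and $\dv\omega=-D$. Geometrically, $F'=Y\setminus D$ arises from $F$ by successively deleting disjoint affine lines.

If $Y$ is a conic bundle, then $U$ is $\C^{*}$-fibered and Theorem \ref{thm:fib} applies. If $Y$ is a del Pezzo surface of degree at least five, then Theorem \ref{thm:known} (e) applies. So we assume from now on that
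\[
Y\text{ is a del Pezzo surface of degree }d\le4\text{ and of Picard rank one over }L.
\]
Geometrically, $D$ is a smooth elliptic curve or a cycle of $n\ge1$ rational curves. We call these the \emph{elliptic case} and the \emph{cycle case}. Since $-K_{Y}$ is primitive, the Galois group permutes the components of $D$ transitively. In particular $n$ divides $d$.

\subsection{Monodromy and periods}

Choose a finite set $\Sigma\subset\A^{1}$ such that $t$ and the family $(Y,D)$ are topologically locally trivial over $B=\A^{1}\setminus\Sigma$. We enlarge $\Sigma$ whenever it is convenient. Fix $b\in B$, and closed discs $\Delta_{c}$ $(c\in\Sigma)$ which meet only at $b$, such that $c$ is the only point of $\Sigma$ in $\Delta_{c}$.

Put $H=H_{2}(F'_{b})\cong H^{2}_{c}(F'_{b})$. There is an exact sequence
\[
0\to H'\to H\to\Lambda\to0,\qquad H'=H^{1}(D_{b}),\quad\Lambda=D_{b}^{\perp}\subset H^{2}(Y_{b}),
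\]
and likewise over $\Z$. Here $D_{b}^{\perp}$ is the orthogonal complement of all the components. The dimension of $H'$ is two in the elliptic case and one in the cycle case. The monodromy group of $\Lambda$ is finite. It has no non-zero invariant, since $Y$ has Picard rank one.

Let $M_{c}$ be the monodromy on $H$ along $\partial\Delta_{c}$, and let $N_{c}$ be the kernel of $H\to H_{2}(t^{-1}(\Delta_{c}))$. For $x\in H$, the period $\pi(x)=\int_{x}\omega$ is a multivalued holomorphic function on $B$ of moderate growth.

The first part of the next lemma is familiar for polynomials on affine space (see \cite{NN}).

\begin{lem}\label{lem:van}
\begin{enumerate}
\item[\textup{(1)}] We have $(M_{c}-1)H\subset N_{c}$, and the sum of the $N_{c}$ is direct.
\item[\textup{(2)}] If $M_{c}x=x$, then $\pi(x)$ is holomorphic at $c$.
\end{enumerate}
\end{lem}

\begin{proof}
(1): The inclusion is clear. By excision and the acyclicity of $U$,
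\[
H_{2}(F_{b})\cong H_{3}(U,F_{b})\cong\bigoplus_{c}H_{3}(t^{-1}(\Delta_{c}),F_{b}).
\]
The summand indexed by $c$ maps onto the kernel of $H_{2}(F_{b})\to H_{2}(t^{-1}(\Delta_{c}))$. Finally $H$ injects into $H_{2}(F_{b})$, because the deleted curves are affine lines.

(2): Over a circle around $c$, the class $x$ sweeps out a $3$-cycle. It bounds in $U$, so the integral of $(t-c)^{j}\Omega$ over it is zero. That is, $\oint(t-c)^{j}\pi(x)\,dt=0$ for all $j\ge0$.
\end{proof}

\begin{lem}\label{lem:alpha}
After a translation of $t$, the following hold.
\begin{enumerate}
\item[\textup{(1)}] $M_{0}-1$ is invertible on $H'$, and $M_{c}$ is trivial on $H'$ for $c\ne0$.
\item[\textup{(2)}] $\pi|_{H'}=t^{-\alpha}p(t)\,\ell$. Here $\ell\colon H'\to\C$ is a constant linear map, $p$ is a polynomial with $p(0)\ne0$, and $\alpha>1$ is rational.
\item[\textup{(3)}] $N_{c}=(M_{c}-1)H$ for every $c$, and $H'\subset N_{0}$.
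\end{enumerate}
\end{lem}

\begin{proof}
Let $\theta$ be the residue of $\omega$ along $D$ in the elliptic case, and its double residue at a node in the cycle case. Up to a constant, $\pi|_{H'}$ is given by the periods of $\theta$, or by $\theta$ itself. Residues of logarithmic forms are logarithmic. So $g(t)(\theta\wedge dt)^{m}$ is logarithmic on the elliptic surface $E$ swept out by $D$, or on the curve swept out by the node.

In the cycle case this gives $|g|^{1/m}|\theta|=O(1/|t|)$ at infinity. In the elliptic case, make a base change so that $E$ is semistable over infinity. We get the same bound for the ratio of $\theta$ to a generator of the relative dualizing sheaf, whose periods are $O(\log|t|)$. As $g$ is non-constant, in both cases there is $\delta>0$ with
\begin{equation}\label{eq:decay}
\pi|_{H'}=O(|t|^{-1-\delta})\qquad(t\to\infty).
\end{equation}
Here and below, estimates for multivalued functions are taken in sectors.

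Suppose that every $M_{c}$ has a non-zero fixed vector in $H'$. In the cycle case $\pi|_{H'}$ is then an entire function by Lemma \ref{lem:van} (2), so it is zero by \eqref{eq:decay}. This is absurd. In the elliptic case each $M_{c}$ is unipotent on $H'$. One period is holomorphic at $c$, and the ratio of the periods grows at most logarithmically. Together with \eqref{eq:decay}, this shows that $\theta\wedge dt$ is square integrable on $E$. Then $p_{g}(E)>0$, contrary to Lemma \ref{lem:basic} (3).

So we may assume that $M_{0}-1$ is invertible on $H'$. Then $H'\subset N_{0}$. For $c\ne0$ we get $(M_{c}-1)H'\subset N_{0}\cap N_{c}=0$, which proves (1).

By Lemma \ref{lem:van} (2), the periods on $H'$ are entire functions of $\log t$. In the elliptic case their ratio omits a half plane, so it is constant. Thus $\pi|_{H'}=e(t)\ell$ for a function $e$, which $M_{0}$ multiplies by a root of unity. By moderate growth $e=t^{-\alpha}p(t)$ with $p$ a polynomial and $p(0)\ne0$. Now \eqref{eq:decay} gives $\alpha>1$, which proves (2).

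The sum of the spaces $(M_{c}-1)H$ contains $H'$ and maps onto $\Lambda$. So it is $H$, and (3) follows from Lemma \ref{lem:van} (1).
\end{proof}

We normalize the periods by putting
\[
\psi=\frac{t^{\alpha}}{p(t)}\,\pi,\qquad\text{so that}\quad\psi|_{H'}=\ell.
\]
The group $\Pic^{0}(D_{t})\cong\C/\ell(H'_{\Z})$ is a constant elliptic curve or $\C^{*}$. For $x\in H_{\Z}$, the class of $\psi(x)$ in this group is, up to sign, the restriction to $D_{t}$ of the line bundle defined by the image of $x$ in $\Lambda_{\Z}$. This is the classical description of the \emph{period point} of $(Y_{t},D_{t})$; see \cite{Loo}, \cite[\S1]{GHK}. The restriction depends algebraically on $t$. Hence $\psi$ grows at most logarithmically at every point of $\P^{1}$, and in the elliptic case it is bounded there.

The next lemma is the key step, and it is where the inequality $\alpha>1$ is used.

\begin{lem}\label{lem:log}
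The function $\nu=t\,d\psi/dt$ is a constant linear map $H\to\C$. It vanishes on $H'$ and on $N_{c}$ for all $c\ne0$. In the elliptic case $\nu=0$.
\end{lem}

\begin{proof}
Put $\sigma=\pi/p=t^{-\alpha}\psi$. This is a holomorphic section of the flat bundle on $B$ with fiber $H^{\vee}\otimes\C$. We first show that $\sigma\,dt$ is exact. By Lemma \ref{lem:van} (1),
\[
H_{1}(B,H)=\Bigl\{(x_{c})\ \Big|\ \sum(M_{c}-1)x_{c}=0\Bigr\}=\bigoplus_{c}\ker(M_{c}-1).
\]
So it is enough to see that $\sigma(x)$ is holomorphic at $c$ when $M_{c}x=x$. For $c=0$ this is Lemma \ref{lem:van} (2). For $c\ne0$ it holds because $\sigma(x)$ is single valued near $c$ and grows at most logarithmically. Thus $\sigma\,dt=d\beta$ for a holomorphic section $\beta$ on $B$.

The monodromy $M$ along a large circle is an ordered product $M_{c_{1}}\cdots M_{c_{s}}$, and
\[
M-1=\sum_{i}(M_{c_{i}}-1)M_{c_{i+1}}\cdots M_{c_{s}}.
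\]
By Lemma \ref{lem:van} (1), a vector fixed by $M$ is fixed by every $M_{c}$. Neither $H'$ nor $\Lambda$ has a non-zero invariant, so $M-1$ is invertible on $H$.

Since $\alpha>1$, the integral $\int_{t}^{\infty}\sigma\,dt$ along rays converges. Its sum with $\beta$ is a single valued flat section near infinity, hence zero. It follows that
\[
\beta=O(|t|^{1-\alpha}\log|t|)\quad(t\to\infty),\qquad\beta|_{H'}=\frac{t^{1-\alpha}}{1-\alpha}\,\ell.
\]
Integrating $\sigma$ towards $0$ and using $\alpha>1$ again, we get $\beta=O(|t|^{1-\alpha}|\log|t||)$ there too. Near the other points of $\Sigma$ the section $\beta$ is bounded.

Now consider
\[
\varphi=(1-\alpha)t^{\alpha-1}\beta-\psi.
\]
It vanishes on $H'$, so each $\varphi(x)$ has only finitely many branches. It grows at most logarithmically at every point of $\P^{1}$. Therefore $\varphi$ is constant. Differentiating, we obtain
\[
t\frac{d\psi}{dt}=(\alpha-1)(\varphi+\psi)+(1-\alpha)\psi=(\alpha-1)\varphi.
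\]
So $\nu$ is constant and vanishes on $H'$. For $c\ne0$ the factor $t^{\alpha}/p$ is single valued near $c$. Hence $\nu\circ M_{c}=\nu$, and $\nu(N_{c})=0$ by Lemma \ref{lem:alpha} (3). In the elliptic case $\psi=\nu\log t+\text{const}$ is bounded as $t\to0$, so $\nu=0$.
\end{proof}

\subsection{The fibers over $\C^{*}$}

Fix $c\in\C^{*}$, and include it in $\Sigma$.

\begin{defi}
Let $\Gamma\to\P^{1}$ be a finite Galois cover and $\tilde c\in\Gamma$ a point over $c$. A \emph{good model at $c$} is a smooth projective family $\mc Y$ over a neighborhood of $\tilde c$, with an anticanonical divisor $\mc D$ having relative normal crossings, whose generic fiber is $(Y,D)\times_{L}\C(\Gamma)$.
\end{defi}

Good models exist. In the elliptic case the curve $D_{t}$ and the period point are constant by Lemma \ref{lem:log}. They determine $Y_{t}$ as a blow-up of $\P^{2}$ at points of a cubic, so a product family is a good model. In the cycle case, take $\Gamma$ on which $\Pic Y$ and the orientation of $D$ are trivialized. The period point is a rational map from $\Gamma$ to $\Hom(\Lambda_{\Z},\C^{*})$, and it is regular at $\tilde c$ by Lemma \ref{lem:log}. Pull back the universal family of \cite[\S5]{GHK}. By the Torelli theorem \cite[Theorem 1.8]{GHK}, its general fibers are isomorphic to ours. So it is a good model after enlarging $\Gamma$.

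Take any good model, with central fiber $(Y_{c},D_{c})$ and local parameter $s$ at $\tilde c$. The divisor $D_{c}$ has positive degree on each of its components, so it is nef and big. Let $w_{0}$ be the valuation of $Y_{c}$, and $w_{1}$ the extension over $\tilde c$ of the valuation of $F_{c}$. Since $F_{c}$ is reduced, $w_{1}$ is unique, its ramification index is $w_{1}(t-c)$, and the inertia group $I$ of $\tilde c$ acts trivially on its residue field.

\begin{lem}\label{lem:lc}
The valuation $w_{1}$ is monomial along a stratum of $\mc D+Y_{c}$. In the cycle case we have $n\le2$.
\end{lem}

\begin{proof}
Let $\omega_{0}$ generate $\omega_{\mc Y/\Gamma}(\mc D)$, and put $\Theta=\omega_{0}\wedge ds/s$. The periods of $\omega_{0}$ on $H'$ are units at $\tilde c$. By Lemma \ref{lem:alpha} (2), the form $\Omega$ is a unit times $p(t)(t-c)\Theta$. On the other hand $a(w_{1},\Omega)=w_{1}(t-c)$, because $\Omega$ has order zero along $F_{c}$. Hence $a(w_{1},\Theta)=-w_{1}(p)\le0$. So $w_{1}$ is a log canonical place of the normal crossing pair $(\mc Y,\mc D+Y_{c})$, which is the first assertion.

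Suppose that $n\ge3$. Then $n=d$, and the components $D_{i}$ of $D$ are lines. Let $\mc N$ be the closure of the sum of all the other lines. Its class is a positive multiple of $-K_{\mc Y}$, since $Y$ has Picard rank one.

The specialization of such a line has degree one and meets every $D_{i}$ non-negatively. If it contained $D_{i}$, its other components would be disjoint from $D_{c}$, and its intersection with $D_{i}$ would be $-1$. So it meets $D_{c}$ in a single smooth point, and $\mc N$ contains no stratum of $\mc D+Y_{c}$.

For small $\epsilon>0$, the anticanonical model of $\mc Y$ is thus the relative log canonical model of $(\mc Y,\mc D+\epsilon\mc N+Y_{c})$. By the uniqueness of stable limits, $I$ acts regularly on it. The group $I$ fixes the center of $w_{1}$ pointwise, so it fixes a node of $D_{c}$. It preserves the orientation of the cycle by Lemma \ref{lem:alpha} (1). Hence $M_{c}$ preserves every component of $D$.

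This holds for all $c\ne0$. The monodromy therefore acts on the cycle through $M_{0}$ alone, which is a reflection. This contradicts the transitivity on the components.
\end{proof}

\begin{lem}\label{lem:main}
We have $w_{0}=w_{1}$. Moreover, the class of every complete curve in $Y_{c}\setminus D_{c}$ lies in $N_{c}$.
\end{lem}

\begin{proof}
We first show that $w_{0}\ge0$ on $R$. Suppose that $x\in R$ and $w_{0}(x)=-j<0$. Then $y=s^{j}x$ restricts to a non-zero regular function $\bar y$ on $Y_{c}\setminus D_{c}$, while $w_{1}(y)>0$. In particular $w_{1}\ne w_{0}$. Let $v$ be the monomial valuation on $Y_{c}$ which gives the branches of $D_{c}$ the same weights as $w_{1}$. Then $v(\bar y)\ge w_{1}(y)>0$.

The valuation $v$ is proportional to that of a curve $E$. This is a component of $D_{c}$, or the exceptional curve of a blow-up of a node with some weights $(a_{1},a_{2})$. By Lemma \ref{lem:lc}, $E$ meets every other boundary curve. The polar divisor $P$ of $\bar y$ is non-zero and supported on those curves, and the zero divisor of $\bar y$ contains $E$. So $P^{2}\ge P\cdot E>0$.

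However, the other boundary curves span a negative semidefinite lattice:
\begin{itemize}
\item If $D_{c}$ is irreducible and $E=D_{c}$, there are no other curves.
\item If $D_{c}$ is irreducible and $E$ is exceptional, the strict transform of $D_{c}$ has square $d-(a_{1}+a_{2})^{2}/a_{1}a_{2}\le d-4\le0$.
\item If $n=2$, both components have square $d/2-2\le0$. After the weighted blow-up they have intersection number one, and their squares are at most $-a_{1}/a_{2}$ and $-a_{2}/a_{1}$.
\end{itemize}
This contradiction proves that $w_{0}\ge0$ on $R$.

Thus we have a morphism $\mu\colon\mc Y\setminus\mc D\to U$ near $\tilde c$. The family $\mc Y\setminus\mc D$ is topologically trivial there, so $H\to H_{2}(t^{-1}(\Delta_{c}))$ is induced by the restriction of $\mu$ to $Y_{c}\setminus D_{c}$. If the image of this surface had dimension at most one, it would lie in an affine curve, and we would have $N_{c}=H$. This contradicts $H'\subset N_{0}$. So the image is dense in $F_{c}$, that is, $w_{0}=w_{1}$. Finally $\mu$ contracts complete curves, because $U$ is affine.
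\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cy}]
We claim that $\nu=0$ in the cycle case too. The space $\Lambda$ is spanned by roots, that is, by integral classes of square $-2$. Indeed $\Lambda_{\Z}$ is $E_{8}$, $E_{7}$, $E_{6}$ or $D_{5}$ if $n=1$, and it is $E_{6}$ or $D_{4}$ if $n=2$.

Suppose that $\nu(r)\ne0$ for a root $r$, and lift $r$ to $x\in H_{\Z}$. Some branch of $\psi(x)=\nu(r)\log t+\text{const}$ vanishes at a point $c\in\C^{*}$. Replacing $r$ by its image under a power of $M_{0}$, we may assume that this is the branch on $\Delta_{c}$. On a good model at $c$, the line bundle $r$ is then trivial on $D_{c}$.

We have $\chi(Y_{c},r)=0$ and $H^{2}(Y_{c},r)=0$. If $r$ is not effective, then $H^{1}(Y_{c},r)=0$, and $H^{1}(\mc O_{D_{c}})\ne0$ injects into $H^{2}(r+K_{Y_{c}})=H^{0}(-r)^{\vee}$. So $r$ or $-r$ is effective. Its components are disjoint from $D_{c}$. By Lemmas \ref{lem:main} and \ref{lem:log} we get $\nu(r)=0$, a contradiction.

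The period point is therefore constant. By the Torelli theorem, the general fibers of $(Y,D)$ are isomorphic to one pair $(Y_{*},D_{*})$. Its automorphism group is finite, since $d\le4$. So there is a Galois cover $\Gamma\to\P^{1}$ with group $G\subset\Aut(Y_{*},D_{*})$ such that $U$ is birational to $(Y_{*}\times\Gamma)/G$.

The product $Y_{*}\times\Gamma$ is a good model at every $c\in\C^{*}$. By Lemma \ref{lem:main}, the inertia group over $c$ acts trivially on $\C(Y_{*})$, so it is trivial. Hence $\Gamma$ is branched at most over $0$ and $\infty$. Thus $G$ is cyclic and acts on $\Gamma\cong\P^{1}$ by scaling. By Hilbert's Theorem 90, $U$ is birational to $(Y_{*}/G)\times\P^{1}$. The surface $Y_{*}/G$ is rational by Castelnuovo's theorem.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:rc}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take a non-zero logarithmic form $\eta=g\Omega^{m}$ with $g\in R$. The function $g$ is not constant, since $\Omega$ is not logarithmic by Lemma \ref{lem:basic} (2). Put $U_{g}=\{g\ne0\}$. If $\theta$ is a regular logarithmic $j$-canonical form on $U_{g}$, then $\theta\eta^{j}$ is logarithmic and regular on $U$. Hence $\kb(U_{g})=\kb(U)$.

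We construct a dense open subset $V\subset U_{g}$ and a morphism $V\to B$ whose general fiber is irreducible with $\kb=0$.

If $\kb(U)>0$, remove from $U_{g}$ the indeterminacy locus of its logarithmic Iitaka map. This locus has codimension at least two, so the logarithmic forms do not change. We take the Iitaka fibration of the resulting variety $V$.

If $\kb(U)=0$, let $V=U_{g}$ and let $B$ be the normalization of $\Spec\C[g,g^{-1}]$ in $\C(U)$. Then $\kb(B)\ge0$, and the general fiber has $\kb=0$ by Theorem \ref{thm:known} (c).

When $\kb(U)=2$ the general fiber is a non-complete curve, so it is $\C^{*}$ and Theorem \ref{thm:fib} applies.

In the other cases $B$ is a rational curve. Put $L=\C(B)$. Suppose that the generic fiber $V_{L}$ has a unit $u\notin L$. On a general fiber of $V\to B$, the components of a general level curve of $u$ have $\kb=0$ by Theorem \ref{thm:known} (c). So $U$ is $\C^{*}$-fibered, and Theorem \ref{thm:fib} applies again.

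Suppose finally that all units of $V_{L}$ lie in $L$. Then Lemma \ref{lem:quot} applies to $L$. The curve $\Spec(R\cap L)$ is normal, affine and rational, and its units are constant. So $R\cap L=\C[t]$, and all fibers of $t$ are prime divisors. As $g$ is a unit on $V_{L}$, we have $g\in\C[t]$. The map to $B$ has no indeterminacy on $U_{g}$, so $V_{L}$ is the whole generic fiber of $t$. Now $U$ is rational by Proposition \ref{prop:cy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rc}]
Let $X$ be a smooth projective compactification with simple normal crossing boundary $D=\sum D_{i}$.

(1): By Theorem \ref{thm:main} we may assume that $\kb(U)=-\infty$. By log abundance for $3$-folds \cite{KMM}, the $(K_{X}+D)$-minimal model program ends with a Mori fiber space $(X',D')\to Z$.

If $Z$ is a point, then $X'$ is rationally connected by \cite{Zha}. If $Z$ is a curve, then $Z\cong\P^{1}$ and the general fiber is rational, so $X'$ is rationally connected by \cite{GHS}. If $Z$ is a surface, a general fiber is a smooth rational curve which meets $D'$ at most once. The map $X'\dashrightarrow X$ is an isomorphism near this curve, since it fails to be one only in codimension at least two. So $U$ is generically fibered by affine lines, and it is rational by Theorem \ref{thm:fib}.

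(2): For contractible $U$ the deduction from (1) is due to \cite{LR}. We give an argument for homology cells. We have $\CH^{1}(U)=0$ by Lemma \ref{lem:basic} (1), and $\CH^{3}(U)=0$ because $\CH_{0}(X)=\Z$.

By \cite{BS}, an element of $\CH^{2}(X)_{\Q}$ vanishes if its cohomology class and its Abel--Jacobi invariant do. The Gysin maps
\[
\bigoplus H^{1}(D_{i})\to H^{3}(X),\qquad\bigoplus H^{2}(D_{i})\to H^{4}(X)
\]
are surjective because $U$ is acyclic, and $H^{2}(D_{i})$ is spanned by divisors by Lemma \ref{lem:basic} (3). So $\bigoplus\Pic(D_{i})_{\Q}\to\CH^{2}(X)_{\Q}$ is surjective, and $\CH^{2}(U)$ is a torsion group. Its $j$-torsion is a subquotient of $H^{3}_{\text{\'et}}(U,\mu_{j}^{\otimes2})=0$ by \cite{MS}. Hence $\CH^{2}(U)=0$.

Vector bundles on a smooth affine complex $3$-fold are determined by their rank and their Chern classes in the Chow groups \cite{MM,AF}. So all vector bundles on $U$ are trivial.
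\end{proof}

\end{document}
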